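# The spectrum of a deformed Wigner matrix is universal in total variation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a vanishing error in total variation, how the joint law of all eigenvalues of a Wigner matrix depends on the law of its entries. We allow a finite-rank deformation with arbitrary eigenvectors and with subcritical, critical or supercritical eigenvalues. The entries need a density, which may be discontinuous. The eigenvalues other than the outliers follow the law of the Gaussian model, tilted by an explicit function of two traces. The tilt involves only the fourth cumulant. If the third cumulant vanishes, the outliers are asymptotically independent of all the other eigenvalues. In particular, an undeformed Wigner matrix with zero fourth cumulant can be coupled with a GOE or GUE matrix so that the two spectra are equal with probability tending to one.

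## 1. Introduction

Capitaine, Donati-Martin and Féral [CDF] found that the outliers of a deformed Wigner matrix have non-universal fluctuations, although local eigenvalue statistics are universal. This raises a general question: what exactly does the spectrum remember about the entries? We answer it for all functions of the spectrum at once.

### 1.1 The model

Let $\mathcal H$ be the space of real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) $N\times N$ matrices, with inner product $\langle B,B'\rangle=\frac\beta2\operatorname{tr}BB'$. Let $\mathcal E$ be the orthonormal basis consisting of $\sqrt{2/\beta}\,E_{ii}$, of $(E_{ij}+E_{ji})/\sqrt\beta$ and, if $\beta=2$, of $\mathrm i(E_{ij}-E_{ji})/\sqrt2$, where $i<j$. We say that these elements *sit at* $(i,i)$ or $(i,j)$.

A law $\mu$ on $\mathbb R$ is *standard* if it has mean $0$, variance $1$, and tails $\mu(|x|>s)\le C\exp(-s^c)$. As in [CDF], put
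$$H=N^{-1/2}\sum_{e\in\mathcal E}\xi_e\,e,\qquad M=M^\mu=H+A,\qquad A=\sum_{j=1}^r\theta_{j,N}\,v_jv_j^*,$$
where the $\xi_e$ are independent with law $\mu$. The rank $r\ge0$ is fixed, and the $v_j$ are arbitrary deterministic orthonormal vectors, real if $\beta=1$. We fix nonzero reals $\theta_j$. We assume $\theta_{j,N}=\theta_j$ if $|\theta_j|\ne1$, and $\theta_{j,N}=\theta_j+O(N^{-1/3})$ if $|\theta_j|=1$. Thus the critical window is included.

We write $\lambda(B)$ for the increasing vector of eigenvalues of $B$. The letter $G$ denotes a standard Gaussian vector in $\mathcal H$, that is, a GOE or GUE matrix.

**Definition.** A standard law is *regular* if it has a density $f=f_++f_-$, where $f_\pm\ge0$ have bounded variation and, for some $c>0$,
$$f(x\pm y)\ge c\,f_\pm(x)\qquad\text{for all }x\in\mathbb R,\ 0<y<c.\tag{1}$$

Every bounded density with finitely many monotone pieces satisfies this condition. Indeed, the condition is preserved under finite sums. For a positive nonincreasing piece on $(p,q)$, take $f_+=f1_{(p,p+c)}$ with $c$ small; increasing pieces are symmetric. So all standard log-concave laws are regular, including the uniform and exponential laws and the examples $\exp(-|x|^\alpha)$ of [CDF]. Condition (1) is also preserved under convolution with any probability measure.

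### 1.2 Results

The *outliers* of $M$ are its largest eigenvalues, one for each $\theta_j>1$, and its smallest eigenvalues, one for each $\theta_j<-1$. They are matched with these $\theta_j$ in order. Let $Z$ be the vector of rescaled outliers $\sqrt N(\lambda-\theta_j-\theta_j^{-1})$.

Let $\lambda^{\rm in}$ be the vector of all remaining eigenvalues, which we call *inner*. Let $\mathsf P_N$ be its law, and let $\mathsf Q_N$ be its law for Gaussian $\mu$ and the same $A$. If all $|\theta_j|\le1$, these are the laws of the entire spectrum.

Define polynomials $T_k$ by $T_k(w+w^{-1})=w^k+w^{-k}$. Set $d_k=(2/\beta-1)1_{k\text{ even}}-N1_{k=2}$ and
$$Y_k=\sum_{\lambda\text{ inner}}T_k(\lambda)-d_k-\sum_{|\theta_j|\le1}\theta_j^k+\sum_{|\theta_j|>1}\theta_j^{-k}.$$
With $\kappa=\int x^4d\mu-3>-2$, define
$$L=\sqrt{\frac2{2+\kappa}}\ \exp\Big(\frac{\beta\kappa}{8(2+\kappa)}Y_2^2+\frac\kappa8Y_4-\frac{\kappa^2}{16\beta}\Big).$$
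For a signed measure $\nu$, let $\|\nu\|=\sup_{|F|\le1}\int F\,d\nu$. The total variation distance $d_{TV}$ is half this norm of the difference. The symbol $\mathcal L$ denotes the law of a random variable.

**Theorem 1.** *Let $\mu$ be regular.*

*(a) We have*
$$\lim_{R\to\infty}\limsup_{N\to\infty}\big\|\mathsf P_N-\min(L,R)\,\mathsf Q_N\big\|=0.$$
*Hence $\mathsf P_N$ and $\mathsf Q_N$ are mutually contiguous, and $d\mathsf P_N/d\mathsf Q_N-L\to0$ in probability. Moreover $\|\mathsf P_N-\mathsf Q_N\|\to0$ if and only if $\kappa=0$.*

*(b) If $\int x^3d\mu=0$, then $\|\mathcal L(Z,\lambda^{\rm in})-\mathcal L(Z)\otimes\mathsf P_N\|\to0$.*

*(c) If $Z$ converges in law along a subsequence, it converges in total variation along that subsequence.*

The limit laws of $Z$ are known [CDF, PRS, KY2]. So for symmetric regular $\mu$, Theorem 1 describes the law of the whole spectrum. Its only non-universal features are the outlier fluctuations, the variance of $Y_2$ and the mean of $Y_4$.

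When four moments match we also obtain a rate. Put $p_i=\sum_j|v_j(i)|^2$, so that $\sum_ip_i=r$.

**Theorem 2.** *Let $\mu,\mu'$ be regular with the same first four moments. For every $\varepsilon>0$ and all large $N$,*
$$\big\|\mathcal L(\lambda(M^\mu))-\mathcal L(\lambda(M^{\mu'}))\big\|\le N^\varepsilon\big(N^{-1}+\max_ip_i\big)^{1/2}.$$
*For $A=0$ the bound is $N^{-1/2+\varepsilon}$.*

**Corollary 3 (spectral detection).** *Let $\mu$ be regular, $|\theta|<1$, and let $v=v_N$ be any unit vectors. Then*
$$\lim_{N\to\infty} d_{TV}\big(\lambda(H+\theta vv^*),\lambda(H)\big)=\operatorname{erf}\Big(\tfrac14\sqrt{\beta\big[-\log(1-\theta^2)+\big(\tfrac1{2+\kappa}-\tfrac12\big)\theta^4\big]}\Big).$$

**Corollary 4 (the edge).** *For regular $\mu$ and fixed $n$, the $n$ largest inner eigenvalues, rescaled as $N^{2/3}(\lambda-2)$, have the same limit laws as in the Gaussian model. This includes the critical window, for arbitrary $v_j$.*

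Some regularity is unavoidable in Theorem 1, because $\mathsf P_N$ and $\mathsf Q_N$ are mutually singular when $\mu$ is discrete. We do not claim that (1) is necessary.

### 1.3 Previous results

*Local statistics.* Their universality is due to Erdős, Schlein, Yau and collaborators and to Tao and Vu [EPRSY, ESY, TV, BEYY]; see [BH] for a recent approach. These theorems, including the four moment theorem of [TV], concern correlation functions of fixed order or smooth functions of boundedly many eigenvalues.

*Statistics of the whole spectrum.* Smooth linear statistics are classical [BY]. Finer statistics have been treated one at a time: extreme gaps in [B, LLM, Zh], and the maximum of the characteristic polynomial in [BLZ]. The last paper proves universality to leading order, and up to a tight error for Gaussian-divisible entries. For regular laws, Theorem 1 transfers tightness of every statistic from the Gaussian ensemble. If $\kappa=0$, it transfers every limit law.

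*Total variation.* The reverse heat flow [EPRSY] approximates a Wigner matrix with smooth entries by a nearby Wigner matrix with a small Gaussian component. Chen and Li [ChL] relate low-degree indistinguishability from the GOE to the failure of eigenvalue tests after Gaussian noise is added, which is close in spirit to our Section 5. To our knowledge, neither contiguity nor total variation convergence of Wigner spectra to the Gaussian ones has been proved before, even for $A=0$.

*Deformations.* Knowles and Yin [KY1, KY2] describe the outliers and the extreme inner eigenvalues outside the critical window. The Gaussian critical laws are in [BBP, Pe, BV]. For $A_{ij}=\theta/N$, the outlier and the linear statistics are jointly Gaussian in the limit, with a covariance that depends on the third moment [BLW]. This explains the hypothesis in (b).

*Detection.* For Gaussian noise, the eigenvalues cannot reliably detect a subcritical spike [MRZ]. For non-Gaussian noise, the full matrix can detect some subcritical spikes [PWBM]. Chung and Lee [CL] found the best test among linear statistics. For $\beta=1$, its limiting error is one minus the limit in Corollary 3. Their test is therefore optimal among all tests based on the eigenvalues.

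### 1.4 Method

The proof rests on two observations about a bounded function of the spectrum that has been smoothed by Gaussian noise.

First, it varies in each single entry only on a scale $\sqrt N$ times larger than the noise (Section 3). This lets us double the Gaussian component of the entries repeatedly, from a negligible size to order one, at almost no cost (Section 4). We use Lindeberg replacement as in [TV], and a deconvolution in the spirit of [EPRSY].

Second, once the noise has order one, the gradient in the eigenvalues is the restriction of a function of one variable with bounded derivatives. Hence only linear statistics matter (Section 5). The outliers are then separated from the rest by Girsanov's theorem (Section 6).

## 2. Known inputs

"With high probability" (w.h.p.) means with probability at least $1-N^{-D}$ for every $D$ and all large $N$. The number $\varepsilon>0$ is fixed and arbitrarily small. Let $m$ be the Stieltjes transform of the semicircle law on $[-2,2]$, and let $\gamma_1<\dots<\gamma_N$ be the quantiles of that law.

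**(I1) Isotropic law** [BEKYY, Theorems 2.12 and 2.15]. Let the $\xi_e$ be independent and standard with uniform tail constants; their laws may differ. Let $v,w$ be deterministic unit vectors. W.h.p., for all $z=E+\mathrm i\eta$ with $|z|\le C$ and $\eta\ge N^{\varepsilon-1}$,
$$|v^*(H-z)^{-1}w-m(z)v^*w|\le N^\varepsilon\Big(\sqrt{\frac{\operatorname{Im}m(z)}{N\eta}}+\frac1{N\eta}\Big).$$
At a fixed distance from $[-2,2]$, the bound $N^{\varepsilon-1/2}$ holds down to the real axis. (For $\beta=1$, the normalization in [BEKYY] differs by a factor $1+O(1/N)$, which does not affect these bounds.)

**(I2) Locations** [EYY; KY1, Theorem 2.7; KY2, Theorem 2.5]. Uniformly over $A$ of bounded rank and norm, the following hold w.h.p.

- The empirical law of $H+A$ is within Kolmogorov distance $N^{\varepsilon-1}$ of the semicircle law.
- The eigenvalue matched with an eigenvalue $\theta$ of $A$, $|\theta|>1$, is within $N^{\varepsilon-1/2}$ of $\theta+1/\theta$.
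- Every other eigenvalue $\lambda_a$ is within $N^{\varepsilon-2/3}$ of $\gamma_a$.

Here rigidity passes from $H$ to $H+A$ by interlacing. The windows of width $N^{-1/3+o(1)}$ around $\pm1$ that [KY1] excludes are covered by monotonicity of the eigenvalues in $A$. Moreover, if $\liminf|\theta|>1$, then $\sqrt N(\lambda-\theta-1/\theta)$ is tight.

**(I3) Linear statistics** [BY]. Put $X_k(B)=\operatorname{tr}T_k(B)-d_k$. The sequence $X(H)=(X_k(H))_{k\ge1}$ converges in law to a product $\pi_\kappa$ of Gaussian measures. The $k$-th factor is $\mathcal N(0,2k/\beta)$, except that the second has variance $2(2+\kappa)/\beta$ and the fourth has mean $\kappa/\beta$.

As a function of the second and fourth coordinates, $L$ is exactly $d\pi_\kappa/d\pi_0$.

We record one consequence. For small $w$,
$$-\log\det(1-wB+w^2)=\sum_{k\ge1}\operatorname{tr}T_k(B)\,w^k/k.$$
With $z=w+1/w$, (I1) gives $\det(z-H-A)/\det(z-H)\to\prod_j(1-\theta_jw)$ in probability, uniformly on a small circle. Hence
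$$X_k(H+A)=X_k(H)+\sum_j\theta_j^k+o_P(1),\qquad Y_k=X_k(H)+o_P(1).\tag{2}$$

## 3. The influence of one entry

Let $F:\mathcal H\to[-1,1]$ be a measurable function of the eigenvalues. For $t>0$ put
$$\Phi(B)=\mathbb E\,F\big(B+\sqrt{t/N}\,G\big).$$
This function is smooth and invariant under conjugation. For a unit vector $e\in\mathcal H$, let $\partial_e$ be the derivative in the direction $e/\sqrt N$. For orthonormal $e_1,\dots,e_n$, differentiating the Gaussian density gives
$$\partial_{e_1}^{k_1}\cdots\partial_{e_n}^{k_n}\Phi(B)=t^{-\sum k_l/2}\,\mathbb E\Big[F\big(B+\sqrt{t/N}\,G\big)\prod_l\mathrm{He}_{k_l}(\langle G,e_l\rangle)\Big],\tag{3}$$
where $\mathrm{He}_k$ is the monic Hermite polynomial.

**Lemma 5.** *Suppose that $B$ has an orthonormal eigenbasis $(u_a)$ with $|u_a(i)|^2\le q_i$ for all $a,i$. If $e\in\mathcal E$ sits at $(i,j)$, then*
$$|\partial_e^5\Phi(B)|\le Ct^{-5/2}(q_iq_j)^{5/4},$$
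*with an absolute constant $C$.*

*Proof.* Let $\sigma_a$ be independent uniform signs, and let $O=\sum_a\sigma_au_au_a^*$. This matrix is self-adjoint and unitary (real if $\beta=1$), and it commutes with $B$. With $e_\sigma=OeO$, we therefore have $\Phi(B+xe)=\Phi(B+xe_\sigma)$ for all real $x$.

Apply (3) to $e_\sigma$, average over $\sigma$, and use Cauchy–Schwarz in $G$. For unit vectors $e,e'$ we have $\mathbb E[\mathrm{He}_5(\langle G,e\rangle)\mathrm{He}_5(\langle G,e'\rangle)]=5!\langle e,e'\rangle^5$. Thus
$$t^5|\partial_e^5\Phi(B)|^2\le\mathbb E_G\big(\mathbb E_\sigma\mathrm{He}_5(\langle G,e_\sigma\rangle)\big)^2=5!\,\mathbb E\langle e_\sigma,e_{\sigma'}\rangle^5=5!\,\mathbb E\langle e,e_\sigma\rangle^5.$$
Here $\sigma'$ is an independent copy of $\sigma$, and we used that $\sigma\sigma'$ is again uniform.

Direct computation gives $|\langle e,e_\sigma\rangle|\le|O_{ii}O_{jj}|+|O_{ij}|^2$. By Khintchine's inequality, for all $i,j$,
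$$\|O_{ij}\|_{L^{10}}^2\le C\sum_a|u_a(i)|^2|u_a(j)|^2\le C\min(q_i,q_j).$$
Hence $\mathbb E|\langle e,e_\sigma\rangle|^5\le C(q_iq_j)^{5/2}$. ∎

**Lemma 6.** *Let $H$ be as in (I1), and let $A$ have bounded rank and norm. W.h.p., for all $e\in\mathcal E$ and $|x|\le N^\varepsilon$, every unit eigenvector $u$ of $H+xe/\sqrt N+A$ satisfies*
$$|u(i)|^2\le C(p_i+N^{4\varepsilon-1})\quad\text{for all }i.$$

*Proof.* Write $A=VDV^*$, where $V$ has columns $v_j$. The eigenvalue $E$ of $u$ is bounded w.h.p. Choose $\eta\in(0,1)$ such that $\rho:=\operatorname{Im}m(E+\mathrm i\eta)$ satisfies $N\eta\rho=N^{4\varepsilon}$, and put $z=E+\mathrm i\eta$. Since $c\eta\le\rho\le1$, we have $\eta\ge N^{4\varepsilon-1}$ and $\rho\ge cN^{2\varepsilon-1/2}$.

Let $v,w$ range over the coordinate vectors and the $v_j$. By (I1),
$$v^*(H-z)^{-1}w=m(z)v^*w+O(N^{-\varepsilon}\rho).$$
By the resolvent identity, adding $xe/\sqrt N$ changes these numbers by $O(N^{\varepsilon-1/2})$. So the same estimate holds for $\mathcal R=(H+xe/\sqrt N-z)^{-1}$.

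The resolvent after adding $A$ is
$$\widetilde{\mathcal R}=\mathcal R-\mathcal RV(D^{-1}+V^*\mathcal RV)^{-1}V^*\mathcal R.$$
The matrix in parentheses has imaginary part at least $\rho/2$, so its inverse has norm at most $2/\rho$. The $i$-th row of $\mathcal RV$ and the $i$-th column of $V^*\mathcal R$ have norm at most $\sqrt{p_i}+C\rho$. Therefore
$$|u(i)|^2\le\eta\operatorname{Im}\widetilde{\mathcal R}_{ii}\le C\eta\rho+Cp_i\eta/\rho\le C(N^{4\varepsilon-1}+p_i).\qquad∎$$

## 4. Creating a Gaussian component

Let $\mu$ be regular. For a signed measure $\omega$, write $\omega_a$ for its image under $y\mapsto ay$.

Fix a small $\tau>0$. Let $w$ be the polynomial of degree at most four whose moments on $[0,1]$, of orders $0,\dots,4$, are $0,0,-\tau,0,3\tau^2$. Then $|w|\le C\tau$ on $[0,1]$. Put $\omega=\delta_0+w(y)1_{[0,1]}(y)\,dy$. For $0<h\le h_0:=\min(c,1)$, with $c$ from (1), define
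$$\nu_h=f_+*\omega_h+f_-*\omega_{-h},\qquad\mu_h=\nu_h*\mathcal N(0,\tau h^2).$$

By (1), the density of $\nu_h$ differs from $f$ by at most $C\tau f$. So for small $\tau$, $\nu_h$ is a probability measure and $\nu_h\le2\mu$.

The measure $\omega*\mathcal N(0,\tau)$ has mass one, and its moments of orders $1,\dots,4$ vanish. Hence $\mu_h$ has the same first four moments as $\mu$. Since $f_\pm$ have bounded variation, $\|\mu_h-\mu\|\le Ch$.

**Proposition 7.** *For fixed $h\le h_0$ and large $N$,*
$$\big\|\mathcal L(\lambda(M^\mu))-\mathcal L(\lambda(M^{\mu_h}))\big\|\le\min\Big(Ch^{1/5}+N^{-1/5},\ N^\varepsilon\big(N^{-1}+\max_ip_i\big)^{1/2}\Big),$$
*where $C$ does not depend on $h$.*

*Proof.* We first compare $\mu_h$ with $\mu_{2h}$, uniformly in $0<h\le h_0/2$. Put $t=\tau h^2$ and $\nu'=\nu_{2h}*\mathcal N(0,3t)$. The two matrices arise from matrices with coordinate laws $\nu_h$ and $\nu'$ by adding $\sqrt{t/N}\,G$. So it suffices to compare the expectations of $\Phi$ under these two coordinate laws, uniformly in $F$.

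We have
$$\nu_h-\nu'=f_+*\zeta_h+f_-*\zeta_{-h},\qquad\zeta=\omega-\omega_2*\mathcal N(0,3\tau).\tag{4}$$
The fixed signed measure $\zeta$ has Gaussian tails, and its moments of orders $0,\dots,4$ vanish.

Replace the coordinates one at a time. Suppose that the current coordinate $e$ sits at $(i,j)$. Let $\phi(x)$ be the expectation of $\Phi$ over the other coordinates when $\xi_e=x$. The error in this step is $\int\phi\,d(\nu_h-\nu')$. We bound it in two ways.

First, $|\phi|\le1$. By (4) and bounded variation, the error is at most $Ch$.

Second, $h^5|\phi^{(5)}|\le C$ everywhere, by (3). All coordinates have mean zero, variance $1-t$ and uniform tails. So Lemma 6 applies after division by $\sqrt{1-t}$. With $q_i=p_i+N^{4\varepsilon-1}$, Lemma 5 gives
$$h^5|\phi^{(5)}(x)|\le C(q_iq_j)^{5/4}\qquad\text{for }|x|\le N^{\varepsilon/2}.$$
By (4), the error equals $\sum_\pm\iint\phi(x\pm hy)f_\pm(x)\,\zeta(dy)\,dx$. Expand in $y$ to fourth order. The polynomial part integrates to zero. The remainder contributes at most $C(q_iq_j)^{5/4}$, because the region $|x|+|y|>N^{\varepsilon/2}$ contributes $O(N^{-D})$ for every $D$.

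The total error between $\mu_h$ and $\mu_{2h}$ is therefore at most
$$C\sum_{i,j}\min\big(h,(q_iq_j)^{5/4}\big).\tag{5}$$
Since $\min(h,(p_ip_j)^{5/4})\le h^{1/5}p_ip_j$, this is at most $Ch^{1/5}+CN^{5\varepsilon-1/4}$. It is also at most
$$C\big(\max_i q_i\big)^{1/2}\Big(\sum_iq_i\Big)^2\le CN^{10\varepsilon}\big(N^{-1}+\max_ip_i\big)^{1/2}.$$

Now sum (5) over the $O(\log N)$ dyadic scales from $h$ down to a scale $h'\le N^{-3}$. At the last scale, the laws of the matrices $M^\mu$ and $M^{\mu_{h'}}$ differ by at most $CN^2h'\le C/N$. As $\varepsilon$ is arbitrary, both bounds follow. ∎

**Proof of Theorem 2.** Use the same $\tau$ and the same fixed $h$ for $\mu$ and $\mu'$. By Proposition 7, it suffices to compare $\mu_h$ and $\mu_h'$. The laws $\nu_h$ and $\nu_h'$ have the same first four moments. Repeat the replacement argument with $t=\tau h^2$, expanding $\phi$ at $0$. The error is at most $C\sum_{i,j}(q_iq_j)^{5/4}$, which was bounded above. ∎

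## 5. After smoothing, only linear statistics matter

From now on $t\in(0,\frac12]$ is fixed and $s_0=1-t$. Constants may depend on $t$. For $x\in\mathbb R^N$, let $K(x)$ be the law of $\lambda(\operatorname{diag}x+\sqrt{t/N}\,G)$.

Write $\Phi(x)=\Phi(\operatorname{diag}x)$ and $g_a=\partial\Phi/\partial x_a$. When the $x_a$ are distinct, let
$$g[a_1,\dots,a_k]=\sum_{l=1}^k\frac{g_{a_l}}{\prod_{n\ne l}(x_{a_l}-x_{a_n})}$$
be the divided differences of the data $x_a\mapsto g_a$.

**Lemma 8.** *Let $x$ have distinct coordinates. Let $I$ be an interval of length $\ell$ containing $n$ of them, and suppose that $\Lambda:=(12N/(tn))^{1/2}\le1/(4\ell)$. Then the polynomial $P_I$ of degree less than $n$ with $P_I(x_a)=g_a$ for all $x_a\in I$ is bounded by $2\Lambda$ on the complex $\ell$-neighbourhood of $I$.*

*Proof.* We claim that for every $k\ge1$,
$$\sum_{a_1,\dots,a_k\text{ distinct}}g[a_1,\dots,a_k]^2\le\frac k2\Big(\frac{\beta N}t\Big)^k\le\Big(\frac{4N}t\Big)^k.\tag{6}$$

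Let $k\ge3$, and set $a_{k+1}=a_1$. Add $\sum_ly_l(E_{a_la_{l+1}}+E_{a_{l+1}a_l})$ to $\operatorname{diag}x$, and work with Taylor series modulo $y_1^2,\dots,y_k^2$. The affected block has characteristic polynomial $\prod_l(z-x_{a_l})-2y_1\cdots y_k$. So its eigenvalues are
$$x_{a_l}+\frac{2y_1\cdots y_k}{\prod_{n\ne l}(x_{a_l}-x_{a_n})}.$$
For the real basis elements $e_1,\dots,e_k$ along this cycle, it follows that
$$\partial_{e_1}\cdots\partial_{e_k}\Phi=2(\beta N)^{-k/2}g[a_1,\dots,a_k].$$
Different cycles give orthonormal products $\prod_l\langle G,e_l\rangle$ in (3), and each cycle arises from $2k$ tuples. Bessel's inequality now gives (6).

For $k=2$, argue in the same way with $\partial_e^2\Phi=2(\beta N)^{-1}g[a,b]$, where $e$ sits at $(a,b)$. For $k=1$, use $\partial_e\Phi=(2/(\beta N))^{1/2}g_a$, where $e$ sits at $(a,a)$.

Now list the $n$ points of $I$ in a uniformly random order $a_1,\dots,a_n$. For every order, Newton's formula says
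$$P_I(z)=\sum_{k=1}^ng[a_1,\dots,a_k]\prod_{l<k}(z-x_{a_l}).$$
Since $n(n-1)\cdots(n-k+1)\ge(n/3)^k$, (6) gives $\mathbb E|g[a_1,\dots,a_k]|\le\Lambda^k$. Averaging over the order, we get $|P_I(z)|\le\sum_k\Lambda^k(2\ell)^{k-1}\le2\Lambda$. ∎

For a set $S$ of indices, define
$$\mathcal D_k(x,y)=\sup\Big\{\Big|\sum_{a\in S}\big(\psi(x_a)-\psi(y_a)\big)\Big|:\ \|\psi\|_{C^k([-3,3])}\le1\Big\}.$$

**Proposition 9.** *Let $S$ omit at most $r$ indices. Let $x,y$ be strictly increasing vectors that agree outside $S$. Suppose that $x_a$ and $y_a$ are within $N^{-3/5}$ of $\sqrt{s_0}\,\gamma_a$ for all $a\in S$. Then for large $N$,*
$$\|K(x)-K(y)\|\le C\,\mathcal D_7(x,y)+CN^{-1/5}.$$

*Proof.* By the mean value theorem, $\Phi(x)-\Phi(y)=\sum_{a\in S}g_a(\bar x)(x_a-y_a)$ for some $\bar x$ on the segment from $x$ to $y$.

Cover $[-2\sqrt{s_0},2\sqrt{s_0}]$ by finitely many open intervals $I$ of length $\ell$ centred in it. Each contains at least $c\ell^{3/2}N$ coordinates of $\bar x$. Thus $\ell^2\Lambda^2\le C\sqrt\ell$, and Lemma 8 applies for a small fixed $\ell$.

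Glue the $P_I$ with a fixed smooth partition of unity, and take a primitive $\psi$. By Cauchy's estimates, $\|\psi\|_{C^7}\le C$. By construction, $\psi'(\bar x_a)=g_a(\bar x)$ for all $a\in S$. Hence
$$\Phi(x)-\Phi(y)=\sum_{a\in S}\big(\psi(x_a)-\psi(y_a)\big)+O\Big(\sum_a|x_a-y_a|^2\Big).$$
The constants do not depend on $F$. ∎

The next lemma provides the compactness needed to control $\mathcal D_7$.

**Lemma 10.** *For every standard law,*
$$\mathbb E\sup_\psi\big|\operatorname{tr}\psi(H)-\mathbb E\operatorname{tr}\psi(G/\sqrt N)\big|\le C,$$
*where $\psi$ ranges over the functions supported in $[-6,6]$ with $\|\psi\|_{C^6}\le1$.*

*Proof.* Let $\Sigma=\operatorname{tr}\exp(\mathrm iuH)$. Duhamel's formula gives the deterministic bounds
$$|\partial_e^k\Sigma|\le C_k|u|^kN^{-k/2},\qquad\sum_e|\partial_e\Sigma|^2\le Cu^2,\qquad\sum_e|\partial_e^3\Sigma|\le C|u|^3.$$
For the last bound, note that $\partial_e^3\Sigma$ is $(\mathrm iu)^3N^{-3/2}$ times an average of $\operatorname{tr}(eU_1eU_2eU_3)$, where the $U_l$ are unitary and do not depend on $e$. If $e$ sits at $(i,j)$ with $i\ne j$, each term of this trace contains an $(i,j)$ or $(j,i)$ entry of some $U_l$. Finally, $\sum_{i,j}|(U_l)_{ij}|\le N^{3/2}$.

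Let $\Sigma^e$ and $(\partial_e\Sigma)^e$ denote the values at $\xi_e=0$. Then
$$|\Sigma-\Sigma^e|\le|\xi_e|\,|(\partial_e\Sigma)^e|+Cu^2\xi_e^2/N,\qquad|(\partial_e\Sigma)^e|\le|\partial_e\Sigma|+Cu^2|\xi_e|/N.$$
Since $\xi_e$ is independent of $(\partial_e\Sigma)^e$, the Efron–Stein inequality gives $\operatorname{Var}\Sigma\le C(u^2+u^4)$.

Along the path $\sqrt s\,H+\sqrt{(1-s)/N}\,G$, the cumulant expansion [CDF, Lemma 4.2] gives
$$\Big|\frac d{ds}\mathbb E\Sigma\Big|\le C\sum_e\big(\mathbb E|\partial_e^3\Sigma|+\sup|\partial_e^4\Sigma|\big)\le C(|u|^3+u^4).$$
So $\Sigma$ differs from its Gaussian mean by at most $C(1+|u|)^4$ in $L^1$. Conclude by Fourier inversion, using $|\hat\psi(u)|\le C(1+|u|)^{-6}$. ∎

## 6. Decoupling the outliers

From now on, $t$ is so small that $\theta_j^2<s_0$ whenever $|\theta_j|<1$. Let $H$ have a standard entry law with a density, and let $\mathcal B$ be an independent standard Brownian motion in $\mathcal H$. Put
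$$M_0=\sqrt{s_0}\,H+A,\qquad M(s)=M_0+N^{-1/2}\mathcal B_{s-s_0}\qquad(s_0\le s\le1).$$
The eigenvalues of $M(s)$ follow Dyson's equation [AGZ, §4.3]:
$$dx_a=\sqrt{\tfrac2{\beta N}}\,dw_a+\frac1N\sum_{b\ne a}\frac{ds}{x_a-x_b},$$
where the $w_a$ are independent Brownian motions. For $s_1\in(s_0,1]$, let $K_{s_1}(x)$ be the law at time $s_1$ of the solution started from $x$ at time $s_0$. Thus $K_1=K$.

Fix $s_1$, and let $\Theta=\{\theta_j:\theta_j^2>s_1\}$. Critical spikes $\pm1$ belong to $\Theta$ when $s_1<1$, but not when $s_1=1$. For $\theta\in\Theta$, let $I_\theta$ be the set of indices of the eigenvalues matched with the spikes $\theta_j=\theta$. Let $I_0$ contain all other indices. Put $\rho_\theta(s)=\theta+s/\theta$, and $z_a=\sqrt N(x_a-\rho_\theta(s))$ for $a\in I_\theta$.

Consider the decoupled system
$$dz_a=\sqrt{\tfrac2\beta}\,dw_a+\Big(\sum_{b\in I_\theta\setminus\{a\}}\frac1{z_a-z_b}-\frac{z_a}{\theta^2-s}\Big)ds\qquad(a\in I_\theta),$$
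$$dx_a=\sqrt{\tfrac2{\beta N}}\,dw_a+\frac1N\Big(\sum_{b\in I_0\setminus\{a\}}\frac1{x_a-x_b}+\sum_{\theta\in\Theta}|I_\theta|\,\chi(x_a-\rho_\theta(s))\Big)ds\qquad(a\in I_0).$$
Here $\chi$ is a bounded Lipschitz function equal to $1/y$ outside a sufficiently small neighbourhood of $0$. Each block is a Dyson equation with an additional Lipschitz drift, so it has a pathwise unique solution [CéL].

Let $\widetilde K_{s_1}(x)$ be the law of this system at time $s_1$. It is a product over the blocks, and each factor depends only on the initial data of its own block.

The block $I_\theta$ is the eigenvalue process of a matrix Ornstein–Uhlenbeck process. Solving that linear equation shows that, at time $s_1$, it has the law of the spectrum of
$$\alpha\operatorname{diag}z(s_0)+\sqrt{\alpha(s_1-s_0)}\,G_\theta,\qquad\alpha=\frac{\theta^2-s_1}{\theta^2-s_0},\tag{7}$$
where $G_\theta$ is a GOE or GUE matrix of size $|I_\theta|$. This kernel does not depend on $N$. It is Lipschitz in $z(s_0)$ for the norm $\|\cdot\|$, with constant at most $\sqrt{\alpha/(s_1-s_0)}$.

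**Lemma 11.** *W.h.p., $x=\lambda(M_0)$ has the following property. If a strictly increasing $x'$ is obtained from $x$ by moving at most $r$ coordinates by at most $N^{-1/3}$, then*
$$\|K_{s_1}(x')-\widetilde K_{s_1}(x')\|\le CN^{-1/10}.$$

*Proof.* Given $M_0$, realize the motion started from $x'$ as the spectrum of $M(s)+\Delta$, where $\Delta$ has rank at most $r$ and norm at most $N^{-1/3}$.

Apply (I2) to $M(s)/\sqrt s$ on a time grid of mesh $N^{-10}$. Then use Weyl's inequality and interlacing. On an event of high probability that does not depend on $\Delta$, the following hold for all $s\in[s_0,s_1]$:

- For $a\in I_\theta$, we have $|x_a(s)-\rho_\theta(s)|\le N^{-3/10}$.
- The eigenvalues with index outside $I_\theta$ are at distance at least $c$ from $\rho_\theta(s)$.
- The empirical law is within Kolmogorov distance $N^{-3/5}$ of the semicircle law $\sigma_s$ of variance $s$.

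By Markov's inequality, w.h.p. this event has conditional probability at least $1-1/N$ given $M_0$.

The function $y\mapsto\int(y-u)^{-1}\sigma_s(du)$ has inverse $g\mapsto1/g+sg$. So at $y=\rho_\theta(s)$ it has value $1/\theta=\rho_\theta'(s)$ and derivative $-1/(\theta^2-s)$.

Let $\delta_a$ be the difference between the two drifts, written for the variables $x_a$ and evaluated along the true motion. On the event above, $\delta_a=O(N^{-3/5})$ for $a\in I_\theta$, and $\delta_a=O(N^{-13/10})$ for $a\in I_0$. Hence
$$N\sum_a\delta_a^2\le CN^{-1/5}.$$

Stop when the left side reaches $2CN^{-1/5}$. Girsanov's theorem removes the drift $\delta$ up to this time, by a change of measure with relative entropy $O(N^{-1/5})$. Under the new measure, the process agrees with the decoupled solution until it is stopped. Pinsker's inequality completes the proof. ∎

Let $K^{\rm in}(x)$ be the marginal of $K(x)$ on the inner eigenvalues. We now compare two initial matrices
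$$M_0=\sqrt{s_0}\,H+A,\qquad M_0'=\sqrt{s_0}\,H'+A',$$
with spectra $x$ and $y$. We assume that $A$ and $A'$ have the same eigenvalues $\theta_{j,N}$ with $|\theta_j|\ge1$. The laws of $H$ and $H'$ may be any two Wigner laws as above, reweighted by densities bounded uniformly in $N$. Such a reweighting preserves tightness and statements that hold w.h.p.

**Proposition 12.** *(i) Couple $M_0$ and $M_0'$ in any way. Let $\Omega_N$ be events such that $1_{\Omega_N}(\operatorname{tr}M_0^k-\operatorname{tr}M_0'^k)\to0$ in probability for every $k$. Then $1_{\Omega_N}\|K^{\rm in}(x)-K^{\rm in}(y)\|\to0$ in probability.*

*(ii) If $X(M_0/\sqrt{s_0})$ and $X(M_0'/\sqrt{s_0})$ converge in law to $\pi$ and $\pi'$, then*
$$\limsup_{N\to\infty}\|\mathbb EK^{\rm in}(x)-\mathbb EK^{\rm in}(y)\|\le\|\pi-\pi'\|.$$

*Proof.* (i) Let $S$ be the set of indices not matched with a spike $|\theta_j|\ge1$. Obtain $y'$ from $y$ by replacing the coordinates outside $S$ with those of $x$. Obtain $y''$ by replacing only the coordinates matched with $|\theta_j|>1$. By (I2), w.h.p. both vectors are strictly increasing and Lemma 11 applies to them. We pass from $x$ to $y$ in three steps.

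*From $x$ to $y'$.* By interlacing, adding $A$ changes $\operatorname{tr}\psi$ by at most $r\|\psi'\|_{L^1}$. Omitting the indices outside $S$ changes it by at most $r\|\psi\|_\infty$. So Lemma 10 shows that $\mathcal D_6(x,y)$ is tight.

The coordinates of $x$ and $y$ outside $S$ differ by $o_P(1)$. Hence, on $\Omega_N$, $\sum_{a\in S}(P(x_a)-P(y_a))\to0$ in probability for every polynomial $P$.

For each $\delta>0$, the unit ball of $C^7([-3,3])$ is covered by finitely many $C^6$-balls of radius $\delta$ centred at polynomials. It follows that $1_{\Omega_N}\mathcal D_7(x,y)\to0$ in probability. Proposition 9 gives $1_{\Omega_N}\|K(x)-K(y')\|\to0$.

*From $y'$ to $y''$.* These vectors differ only in the blocks $\theta=\pm1$, and $\sqrt N|y'-y''|$ is tight by (I2). Take $s_1<1$. The Markov property, Lemma 11 and (7) give, w.h.p.,
$$\|K(y')-K(y'')\|\le\|K_{s_1}(y')-K_{s_1}(y'')\|\le2\sqrt{\frac{1-s_1}{t(s_1-s_0)}}\,\sqrt N|y'-y''|+o(1).$$
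Let $N\to\infty$ and then $s_1\uparrow1$. The left side tends to zero in probability.

*From $y''$ to $y$.* Take $s_1=1$. These two vectors agree on $I_0$, which is now the set of inner indices. Lemma 11 gives $\|K^{\rm in}(y'')-K^{\rm in}(y)\|\to0$.

(ii) Take a maximal coupling of $\pi$ and $\pi'$. By Skorokhod's theorem, realize $M_0$ and $M_0'$ so that the two sequences converge to its two components. Apply (i) on the event that these components are equal. The complement has probability $\frac12\|\pi-\pi'\|$. ∎

## 7. Proof of Theorem 1(a) and the corollaries

Fix a small $h$, and let $t=\tau h^2$. Then $M^{\mu_h}$ has the law of $M_0+\sqrt{t/N}\,G$, where the entries of $H$ follow $\nu_h$ rescaled to variance one. This law has fourth cumulant $\kappa/s_0^2$, and its third moment vanishes if that of $\mu$ does. By Proposition 7,
$$\limsup_N\|\mathsf P_N-\mathbb EK^{\rm in}(x)\|\le Ch^{1/5}.\tag{8}$$

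Let $H'$ be a normalized Gaussian matrix independent of $G$. Then $H^G=\sqrt{s_0}\,H'+\sqrt{t/N}\,G$ is again one. View $L_R=\min(L,R)$ as a bounded continuous function on $\mathbb R^{\mathbb N}$, and put $c_R=\int L_R\,d\pi_0$. Then $c_R\uparrow1$ as $R\to\infty$.

Reweight the law of $H'$ proportionally to $L_R(X(H'))$. Let $\mathsf Q_N'$ be the resulting law of the inner eigenvalues of $H^G+A$. Under this reweighting, $X(H')$ converges in law to $L_R\pi_0/c_R$. By (2), the deformation shifts both limit laws by the same sequence. Proposition 12(ii) therefore gives
$$\limsup_N\|\mathbb EK^{\rm in}(x)-\mathsf Q_N'\|\le\|\pi_{\kappa/s_0^2}-L_R\pi_0/c_R\|.\tag{9}$$

It remains to move the weight from $H'$ to $H^G$. Without reweighting, consider the path $H_u=H'\cos u+N^{-1/2}G\sin u$. Its derivative $\dot H_u$ is a normalized Gaussian matrix independent of $H_u$. So $\frac d{du}X_k(H_u)=\operatorname{tr}(T_k'(H_u)\dot H_u)$ is bounded in $L^2$. It follows that
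$$\mathbb E|X_k(H^G)-X_k(H')|^2\le C_kt,$$
with $C_k$ independent of $t$ and $N$. By (2), tightness, and continuity of $L_R$,
$$\limsup_{h\to0}\limsup_N\|\mathsf Q_N'-L_R(Y)\,\mathsf Q_N\|\le1-c_R.\tag{10}$$

Add (8), (9) and (10), and let $h\to0$. Since $\pi_\kappa=L\pi_0$, we obtain
$$\limsup_N\|\mathsf P_N-L_R(Y)\,\mathsf Q_N\|\le3(1-c_R).$$
This proves the displayed assertion of (a). The other assertions follow because, under $\mathsf Q_N$, $L$ converges in law to a strictly positive variable of mean one, which is constant only if $\kappa=0$. ∎

**Proof of Corollary 3.** Let $\pi_{\kappa,\theta}$ be the translate of $\pi_\kappa$ by $(\theta^k)_{k\ge1}$. The squared Cameron–Martin norm of this shift is
$$\Delta^2=\frac\beta2\Big[-\log(1-\theta^2)+\Big(\frac1{2+\kappa}-\frac12\Big)\theta^4\Big].$$
Hence $d_{TV}(\pi_{\kappa,\theta},\pi_\kappa)=\operatorname{erf}(\Delta/\sqrt8)$, which is the claimed limit.

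The lower bound follows from (I3), (2), and lower semicontinuity of total variation under weak convergence. Propositions 7 and 12(ii), with $A'=0$, bound the upper limit by
$$Ch^{1/5}+d_{TV}\big(\pi_{\kappa/s_0^2,\,\theta/\sqrt{s_0}},\ \pi_{\kappa/s_0^2}\big).$$
Let $h\to0$. ∎

**Proof of Corollary 4.** In the Gaussian model, let $\Gamma$ be a bounded Lipschitz function of the rescaled eigenvalues. Let $\Psi$ be a smooth compactly supported function of $(X_2(H),X_4(H))$. With respect to $G$, the gradient of $\Gamma$ has trace norm $O(N^{1/6})$. The gradient of $\Psi$ has expected operator norm $O(N^{-1/2})$.

The Gaussian covariance identity gives $\operatorname{Cov}(\Gamma,\Psi)=O(N^{-1/3})$. So $\Gamma$ is asymptotically independent of $L$, and Theorem 1(a) gives the claim. ∎

## 8. Proof of Theorem 1(b) and (c)

Keep $h$, $H$ and $M_0$ as in Section 7. Let $z$ be the vector of the variables $z_a(s_0)$ in the blocks with $|\theta|>1$. It is tight by (I2). Let $J(z)$ be the product of the kernels (7) for $s_1=1$. By Lemma 11, in the model with entry law $\mu_h$,
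$$\big\|\mathcal L(Z,\lambda^{\rm in})-\mathbb E[J(z)\otimes K^{\rm in}(x)]\big\|\to0.\tag{11}$$

**Proof of (c).** Suppose that, for the entry law $\mu$, $\mathcal L(Z)$ converges weakly to $\varpi$ along a subsequence. Any further subsequence has a subsequence along which $z$ converges in law. Since $J$ is Lipschitz and does not depend on $N$, $\mathbb EJ(z)$ then converges in norm to some $\varpi_h$.

By (11) and Proposition 7, $\limsup\|\mathcal L(Z)-\varpi_h\|\le Ch^{1/5}$. Lower semicontinuity gives $\|\varpi-\varpi_h\|\le Ch^{1/5}$. Hence $\limsup\|\mathcal L(Z)-\varpi\|\le2Ch^{1/5}$. Let $h\to0$. ∎

For (b), we first prove independence in the sense of weak convergence.

**Lemma 13.** *If $\mathbb E\xi_e^3=0$, then every subsequential limit law of $(z,X(H))$ is a product measure.*

*Proof.* Let $\Psi$ be a smooth compactly supported function of finitely many $X_k(H)$. Let $\Gamma$ be such a function of finitely many statistics
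$$\Sigma=\operatorname{tr}\psi\big(\sqrt N(M_0-\rho_\theta(s_0))\big),\qquad\psi\in C_c^\infty(\mathbb R),\quad|\theta|>1.$$
W.h.p., $\Sigma=\sum_{a\in I_\theta}\psi(z_a)$. These functions determine the law of $z$. So it suffices to show that $\operatorname{Cov}(\Gamma,\Psi)\to0$.

Put $q_i=p_i+1/N$, and let $e$ sit at $(i,j)$. The following bounds hold w.h.p. up to factors $N^{C\varepsilon}$, also after any one coordinate is changed by at most $N^\varepsilon$:
$$|\partial_e\Gamma|\le\sqrt{q_iq_j},\qquad|\partial_e^2\Gamma|\le q_iq_j+N^{-1/2}(q_i+q_j),$$
$$|\partial_e\Psi|\le N^{-1}+N^{-1/2}1_{i=j},\qquad|\partial_e^3\Psi|\le N^{-3/2}.$$

For $\Psi$, use $\partial_eX_k=N^{-1/2}\operatorname{tr}(eT_k'(H))$. By (I1) and Cauchy's formula, the off-diagonal entries of $T_k'(H)$ are $O(N^{\varepsilon-1/2})$. Also $|\partial_e^nX_k|\le CN^{-n/2}$.

For $\Gamma$, let $y_a$ and $u_a$ be the eigenvalues and eigenvectors of $\sqrt N(M_0-\rho_\theta(s_0))$. Perturbation theory gives
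$$\partial_e\Sigma=\sqrt{s_0}\sum_a\psi'(y_a)\,u_a^*eu_a,\qquad\partial_e^2\Sigma=s_0\sum_{a,b}\frac{\psi'(y_a)-\psi'(y_b)}{y_a-y_b}|u_a^*eu_b|^2.$$
The quotient, read as $\psi''(y_a)$ on the diagonal, is bounded. It is $O(N^{-1/2})$ if exactly one of $a,b$ lies in $I_\theta$, and it vanishes if neither does. Lemma 6 and the identity $\sum_b|u_a^*eu_b|^2=|eu_a|^2$ give the stated bounds. Outside the good event all derivatives are polynomially bounded, so that event can be ignored in expectations.

Let $\xi^u$ be obtained from $\xi=(\xi_e)$ by resampling each coordinate independently with probability $u$. Let $\Gamma_e(\cdot)$ and $\Psi_e(\cdot)$ denote $\Gamma(\xi)$ and $\Psi(\xi^u)$ as functions of the coordinate $e$ alone. Differentiating $\mathbb E[\Gamma(\xi)\Psi(\xi^u)]$ in $u$ gives
$$\operatorname{Cov}(\Gamma,\Psi)=\int_0^1\sum_e\mathbb E\operatorname{Cov}_{\xi_e}\big(\Gamma_e(\xi_e),\Psi_e(\xi_e)\big)\,du.$$

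Expand $\Gamma_e$ to first order and $\Psi_e$ to second order at $0$, and use $\mathbb E\xi_e=\mathbb E\xi_e^3=0$. Both the summand and $\mathbb E[\partial_e\Gamma(\xi)\,\partial_e\Psi(\xi^u)]$ then equal $\mathbb E[\Gamma_e'(0)\Psi_e'(0)]$, up to an error at most $N^{C\varepsilon}$ times
$$\sqrt{q_iq_j}\,N^{-3/2}+\big(q_iq_j+N^{-1/2}(q_i+q_j)\big)\big(N^{-1}+N^{-1/2}1_{i=j}\big).$$
Since $\sum_iq_i=r+1$, these errors sum to $O(N^{C\varepsilon-1/2})$. Thus
$$\operatorname{Cov}(\Gamma,\Psi)=\int_0^1\mathbb E\langle\nabla\Gamma(\xi),\nabla\Psi(\xi^u)\rangle\,du+o(1).$$
W.h.p., $\nabla\Gamma$ has bounded trace norm and $\nabla\Psi$ has operator norm $O(N^{-1/2})$. So the integral tends to zero. ∎

**Proof of (b).** Pass to a subsequence along which $z$ converges in law. Let $\tilde z$ and $H'$ be copies of $z$ and $H$ that are independent of each other. By Lemma 13, $(z,X(H))$ and $(\tilde z,X(H'))$ have the same limit law. Couple them so that their difference tends to zero in probability, coordinate by coordinate.

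Put $y=\lambda(\sqrt{s_0}\,H'+A)$. By (2), Proposition 12(i), and the Lipschitz property of $J$,
$$\mathbb E\big\|J(z)\otimes K^{\rm in}(x)-J(\tilde z)\otimes K^{\rm in}(y)\big\|\to0.$$
The expectation of $J(\tilde z)\otimes K^{\rm in}(y)$ is a product measure. Together with (11), this proves (b) for the entry law $\mu_h$.

By Proposition 7, the upper limit in (b) for $\mu$ is therefore at most $Ch^{1/5}$. Let $h\to0$. ∎
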